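# Limit Law for the Maximum of the Characteristic Polynomial of Complex I.I.D. Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum of the log-characteristic polynomial of a complex i.i.d. matrix, recentered by $\frac1{\sqrt2}\log n-\frac3{4\sqrt2}\log\log n$, converges in distribution to a randomly shifted Gumbel variable. The shift is the logarithm of the mass of a critical Gaussian multiplicative chaos, and it depends on the entries only through their fourth cumulant. The maximum may be taken over any centered disc or over the whole plane. This is the non-Hermitian analog of the full Fyodorov–Hiary–Keating conjecture. Previously only the leading order was known, even for Ginibre matrices. The proof combines a scale-by-scale Gaussian interpolation for the Ginibre ensemble with a comparison argument that requires no moment matching.

## 1 Introduction

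Consider an $n\times n$ matrix $X$ with i.i.d. centered complex entries of variance $1/n$, and the field
$$h_n(z):=\log|\det(X-z)|-n\varphi(z),\qquad \varphi(z):=(\log|z|)_+-\tfrac12(1-|z|^2)_+ .$$
Inside the unit disc $h_n$ is logarithmically correlated, with covariance roughly $-\frac14\log(|z-w|^2+n^{-1})$. Cipolloni and Landon [CL1] proved that for $r<1$,
$$\max_{|z|\le r}h_n(z)=\frac{\log n}{\sqrt2}\,(1+o(1))\tag{1.1}$$
in probability, together with an analog for real matrices. They pointed to the lower order terms as a natural next question, and expected (1.1) to persist for $r=1$.

We settle both questions for complex entries. Set
$$m_n:=\frac1{\sqrt2}\log n-\frac3{4\sqrt2}\log\log n .$$
We show that for every $0<r\le\infty$,
$$\sup_{|z|\le r}h_n(z)-m_n\ \Longrightarrow\ \frac1{2\sqrt2}\Big(\mathsf G+\log\mathcal N_\kappa(\{|z|\le r\})+\log C_*\Big).\tag{1.2}$$
Here $\mathsf G$ is a standard Gumbel variable, $C_*$ is a universal constant, and $\mathcal N_\kappa$ is an independent critical chaos whose law depends only on the fourth cumulant $\kappa$ of the entries.

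### 1.1 Extrema of random characteristic polynomials

Fyodorov, Hiary and Keating [FHK] predicted an expansion of the type (1.2) for Haar unitary matrices. Its first two terms were established in [ABB] and [PZ1]. For circular $\beta$-ensembles, tightness was proved in [CMN] and convergence in law in [PZ2]. The leading order for Wigner matrices is in [BLZ].

In two dimensions, (1.1) was first proved for the complex Ginibre ensemble by Lambert [La]. The analog for Coulomb gases is in [LLZ, Pe]. More recent work concerns the measures $|\det(X-z)|^\beta\,d^2z$. For $\beta<2\sqrt2$, they converge after normalization to Gaussian multiplicative chaos. This was shown for normal matrix models in [BDHK] and for i.i.d. matrices in [CL2]. Cai, Fang and Guo [CFG] reached $\beta=2\sqrt2$, and a window of width $(\log n)^{-1/2}$ around it, for complex i.i.d. matrices in the bulk. These limit theorems do not determine the second term of the maximum.

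We treat every fixed $\beta>2\sqrt2$ and deduce (1.2) by sending $\beta\to\infty$. For Gaussian fields, this supercritical phase was described by Madaule, Rhodes and Vargas [MRV] and by Bertacco and Hairer [BeH1]. Their theorem is an essential input for us.

### 1.2 Methods

We study the partition function $Z=n\int e^{\beta(h_n-m_n)}$. No barrier estimate is needed on the matrix side.

#### 1.2.1 The Ginibre ensemble

We replace the scales of $h_n$ by Gaussian ones, from the largest down to $Rn^{-1/2}$ with $R$ a large constant. The interpolation is in the spirit of Slepian and Kahane. On the eigenvalue side, Gaussian integration by parts is replaced by the Ward identity, as in [AHM, BBNY, LS].

The error in that identity must be controlled at a point drawn from the Gibbs measure, where the field is nearly maximal. The key observation is that at stage $R$, the Gibbs measure has a density with moments $R^{O(1)}$ relative to a measure that is independent of the eigenvalues. Unconditional estimates therefore suffice, and the errors are summable over scales. What remains is a Gaussian field with an independent microscopic decoration. A reduction of a similar kind, by other means, appears in [BaH] for the sine-Gordon field.

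#### 1.2.2 General entries

We run the Ornstein–Uhlenbeck flow for a long time and expand in cumulants. Long-time comparisons and the smallness of terms with unmatched indices are familiar at the spectral edge, see e.g. [SX]. Partition functions serve as smooth maxima in [LLM, CL1].

In the bulk, the fourth cumulant term has order one. We compute it using the invariance of $Z$ under unitary conjugation, and find that it generates a smooth random shift of the field. The only local law used is a bound on resolvent entries. A different route to bulk universality without Dyson Brownian motion, for Wigner matrices, is given in [BoH].

### Notations and conventions

We write $\mathbb D_r=\{|z|\le r\}$, and $\mathbb D$ for the open unit disc. The symbols $\partial,\bar\partial$ are Wirtinger derivatives, and $\|\cdot\|_k$ is the $L^k(\mathbb P)$ norm. Brackets $\langle\cdot\rangle$ denote Gibbs averages. The letter $\beta$ is an inverse temperature, not a symmetry class. Constants $c,C$ may depend on $\beta$ and on other fixed parameters, but never on $n$. An event has overwhelming probability if its complement has probability $O(n^{-D})$ for every $D$.

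## 2 Main result

**Definition 2.1.** A *complex i.i.d. matrix* has independent entries distributed as $n^{-1/2}\chi$, where $\mathbb E\chi=\mathbb E\chi^2=0$, $\mathbb E|\chi|^2=1$, and all moments of $\chi$ are finite. We set $\kappa:=\mathbb E|\chi|^4-2\ge-1$. The matrix is *Ginibre* if $\chi$ is Gaussian.

Let $\gamma:=2\sqrt2$ and $\sigma(z):=(1-|z|^2)_+$. Let $\mathfrak h$ be the centered Gaussian field on $\mathbb D$ with covariance $-\frac12\log|z-w|+\frac\kappa4\sigma(z)\sigma(w)$, which exists for all $\kappa\ge-1$ (see [CFG]). With $\mathfrak h_\epsilon$ its mollification at scale $\epsilon$, define
$$\mathcal M_\kappa:=\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\;e^{\gamma\mathfrak h_\epsilon-4\mathbb E\mathfrak h_\epsilon^2}\,d^2z,\qquad \mathcal N_\kappa:=e^{\kappa(1-1/\sqrt2)\sigma^2}\mathcal M_\kappa .$$
The critical chaos $\mathcal M_\kappa$ is locally finite, charges every open set, and a.s. does not charge a given circle. Convolution and white noise approximations give the same measure. See [JSW, Po] for these facts. For $s\ge0$ and an independent standard Gaussian $\mathsf g$, the definition gives
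$$\mathcal N_{\kappa+s}\overset d=\exp\Big(\tfrac\gamma2\big[\sqrt s\,\mathsf g\,\sigma-\tfrac s2\sigma^2\big]\Big)\mathcal N_\kappa .\tag{2.1}$$

**Theorem 2.2.** *There is a universal constant $C_*\in(0,\infty)$ such that the following holds for every complex i.i.d. matrix. We have $\mathcal N_\kappa(\mathbb D)<\infty$ a.s., and for all $0<r\le\infty$ and $x\in\mathbb R$,*
$$\lim_{n\to\infty}\mathbb P\Big(\sup_{|z|\le r}h_n(z)\le m_n+x\Big)=\mathbb E\exp\big(-C_*e^{-\gamma x}\mathcal N_\kappa(\mathbb D_r\cap\mathbb D)\big).\tag{2.2}$$
*Moreover, for every bounded Lipschitz $f:\mathbb C\to\mathbb R$,*
$$\lim_{n\to\infty}\mathbb P\Big(\sup_{\mathbb C}\,(h_n-f)\le m_n\Big)=\mathbb E\exp\Big(-C_*\int e^{-\gamma f}d\mathcal N_\kappa\Big).\tag{2.3}$$

This will follow from a description of the frozen phase.

**Theorem 2.3.** *For each $\beta>\gamma$ there is $C_\beta\in(0,\infty)$ such that, for every complex i.i.d. matrix and every continuous $\phi\ge0$ on $\overline{\mathbb D}$,*
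$$\lim_{n\to\infty}\mathbb E\exp\Big(-n\int_{\mathbb D}\phi\,e^{\beta(h_n-m_n)}d^2z\Big)=\mathbb E\exp\Big(-C_\beta\int\phi^{\gamma/\beta}d\mathcal N_\kappa\Big).$$

**Remark 2.4.** We do not treat real matrices, since Sections 3–6 use the determinantal structure of the complex Ginibre ensemble. The constant $C_*=\lim_{\beta\to\infty}C_\beta$ is not explicit.

### 2.1 Preliminaries

Let $X^z=X-z$, and let $G^z(i\eta)=(H^z-i\eta)^{-1}$ with $H^z=\begin{pmatrix}0&X^z\\X^{z*}&0\end{pmatrix}$. The local law of [AEK1, AEK2], in the form [CES, Theorem 3.1], implies the following. For every $\delta>0$ and $n^{-2}\le\eta\le 1$, with overwhelming probability,
$$\sup_{|z|\le2}\max_{i,j}|G^z_{ij}(i\eta)|\le n^{\delta}\Big(1+\frac1{n\eta}\Big).\tag{2.4}$$

We next state the Gaussian input. Take a smooth, radial, nonincreasing bump supported in $\mathbb D_{1/8}$, and let $\mathfrak K$ be its fourfold convolution power, normalized by $\mathfrak K(0)=1$. Then $\mathfrak K$ is smooth, radial, nonincreasing, positive definite and supported in $\mathbb D_{1/2}$. Let $S_t$ be the centered Gaussian field with
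$$\mathbb E\,S_t(x)S_{t'}(y)=\int_0^{t\wedge t'}\mathfrak K(e^s(x-y))\,ds,$$
and let $\mathcal M^S$ be its critical chaos, which has exponent $2$.

**Theorem 2.5** ([BeH1, Theorem C]; [MRV] for $W=0$). *Let $\alpha>2$. Let $W$ be a stationary random field on $\mathbb R^2$, not necessarily Gaussian, independent of $S$. Assume that it has smooth paths, a finite range of dependence, and all exponential moments. Set*
$$\nu_t(dx):=e^{2t}\exp\Big(\alpha\big[S_t(x)+W(e^tx)-2t+\tfrac34\log t\big]\Big)dx .$$
*Then there is $c\in(0,\infty)$ such that, for all continuous compactly supported $\phi\ge0$,*
$$\lim_{t\to\infty}\mathbb Ee^{-\nu_t(\phi)}=\mathbb E\exp\Big(-c\int\phi^{2/\alpha}d\mathcal M^S\Big).$$

It suffices to know this for range of dependence one. A larger range is reduced to that case by absorbing $S_t-S_{t-s}$ into $W$, for a fixed $s$. The next lemma is proved in Appendix B.

**Lemma 2.6.** *If $W=0$ and $0<\theta<2/\alpha$, then $\sup_{t\ge1}\mathbb E\,\nu_t([0,1]^2)^\theta<\infty$.*

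From now on $\beta>\gamma$ is fixed, and
$$Z[v]:=n\int_{\mathbb C}v\,e^{\beta(h_n-m_n)}d^2z .$$
We call $v$ *admissible* if $v=\exp(-\beta f-\sqrt n(|z|-1)_+)$ with $f$ bounded and Lipschitz. Since $h_n+n|z|^2/2$ is subharmonic, Jensen's inequality gives, for $\lambda>0$,
$$e^{\lambda h_n(z)}\le\lambda n\int_{|w-z|^2\le1/(\lambda n)}e^{\lambda h_n(w)}d^2w .\tag{2.5}$$

**Lemma 2.7.** *Let $X$ be a complex i.i.d. matrix, let $v$ be admissible, and let $\mathcal A=\{|z|\ge1-n^{-1/10}\}$. Then $\mathbb Ee^{2h_n(z)}\le3\sqrt n$ for all $z$, and $\mathbb EZ[v]^{2/\beta}\le n$ for large $n$. Moreover, $\sup_{\mathcal A}h_n-m_n\to-\infty$ and $Z[v\mathbf 1_{\mathcal A}]\to0$ in probability.*

**Proof.** Distinct monomials in the expansion of the determinant are orthogonal. Hence
$$\mathbb E|\det(X-z)|^2=\frac{n!}{n^n}\sum_{j\le n}\frac{(n|z|^2)^j}{j!},$$
which gives the first bound. For a set $A$, let $I_A$ be the integral of $ne^{2(h_n-m_n)}$ over the $n^{-1/2}$-neighborhood of $A$. By (2.5),
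$$\sup_Ae^{2(h_n-m_n)}\le2I_A,\qquad Z[\mathbf 1_A]\le(2I_A)^{\beta/2}.$$
For $A=\mathbb D_2$ we have $\mathbb EI_A\le\sqrt n$. For $A=\{||z|-1|\le n^{-1/10}\}$ we have $\mathbb EI_A\le Cn^{1.4}e^{-2m_n}\to0$. Finally, $h_n$ is subharmonic and bounded above on $\{|z|>1\}$, so there it is at most its maximum on the unit circle. Together with the decay of $v$, this proves the claims. ∎

## 3 Estimates for the Ginibre process

In Sections 3–6, $X$ is Ginibre and lengths are magnified by $\sqrt n$. Thus $\zeta_1,\dots,\zeta_n$ are the eigenvalues of $\sqrt nX$, and $h(x):=h_n(x/\sqrt n)$. Their joint density is proportional to $\prod_{i<j}|\zeta_i-\zeta_j|^2e^{-\sum|\zeta_i|^2}$. We write
$$\mathrm{Fl}(f):=\sum_if(\zeta_i)-\mathbb E\sum_if(\zeta_i).$$

The $\zeta_i$ are determinantal. Their kernel $K_n$ projects onto polynomials of degree less than $n$, multiplied by $e^{-|x|^2/2}$. The limit $K_\infty$ defines the stationary infinite Ginibre process, and $|K_\infty(x,y)|=\pi^{-1}e^{-|x-y|^2/2}$. For $|x|\le(1-d)\sqrt n$,
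$$\int|K_\infty-K_n|^2(x,y)\,dy=(K_\infty-K_n)(x,x)=\tfrac1\pi\mathbb P\big(\mathrm{Poisson}(|x|^2)\ge n\big)\le e^{-cd^2n}.\tag{3.1}$$
We use three standard facts.

**(a) Domination** [Go, Ly]. A determinantal process with a smaller kernel is stochastically dominated. By (3.1), the finite and infinite processes can be coupled to agree on $\mathbb D_{(1-d)\sqrt n}$, except with probability $\pi ne^{-cd^2n}$.

**(b) Mixing** [PDL]. If the events $E,E'$ depend on the points in disjoint sets $A,B$ respectively, then
$$|\mathbb P(E\cap E')-\mathbb P(E)\mathbb P(E')|\le\int_A\int_B|K|^2 .$$
This is negative association [Ly], applied to the increasing functions $\#A\pm\mathbf 1_E$ and $\#B\pm\mathbf 1_{E'}$, where $\#A$ counts the points in $A$.

**(c) Kostlan's theorem** [Ko]. In the infinite process, the squared distances to a given point are distributed as independent $\mathrm{Gamma}(j)$ variables $\Gamma_j$, $j\ge1$. Under the reduced Palm measure at that point, $\Gamma_1$ is omitted.

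Fix $r<1$, and call $\mathbb D_{(1+r)\sqrt n/2}$ the *bulk*. Fix $\varepsilon>0$ small in terms of $r$ and $\beta$. Below, $2\le R\le L\le\varepsilon\sqrt n$ and $|y|\le r\sqrt n+1$. Constants do not depend on $R,L,y$.

We call $f$ a *bump of scale* $s\ge1$ if $\operatorname{osc}f\le C$, $\operatorname{Lip}f\le C/s$, and either $s\ge c\sqrt n$ or $f$ is supported in a disc of radius $Cs$ inside the bulk. The following lemma is a variant of a bound of Breuer and Duits [BD].

**Lemma 3.1.** *For bounded real $f$,*
$$\log\mathbb Ee^{\mathrm{Fl}(f)}\le e^{\operatorname{osc}f}\operatorname{Var}\mathrm{Fl}(f).$$
*Consequently $\|\mathrm{Fl}(f)\|_k\le C_k(\|f\|_{L^\infty}+\|f\|_{L^2})$. If $f$ is a bump, then $\mathbb Ee^{\lambda\mathrm{Fl}(f)}\le C_\lambda$ for all $\lambda\in\mathbb R$.*

**Proof.** Let $P=K_n$ and $M=e^{tf/2}$. Tilting by $e^{t\mathrm{Fl}(f)}$ gives the determinantal process of the projection $P_t$ onto $M\operatorname{Ran}P$. Therefore
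$$\partial_t^2\log\mathbb Ee^{t\mathrm{Fl}(f)}=\|(1-P_t)fP_t\|_{HS}^2 .$$
Since $P_t=MPM^{-1}P_t$ and $(1-P_t)MP=0$,
$$(1-P_t)fP_t=(1-P_t)M\,(1-P)fP\,M^{-1}P_t .$$
So the second derivative is at most $e^{t\operatorname{osc}f}\operatorname{Var}\mathrm{Fl}(f)$, which proves the first claim.

The variance equals $\frac12\iint|f(x)-f(x')|^2|K_n|^2$. It is at most $\|f\|_{L^2}^2$. It is also at most $(\operatorname{Lip}f)^2\,\mathbb E|\sum\zeta_i|^2=n(\operatorname{Lip}f)^2$. For a bump supported in the bulk, it is bounded by (3.1) and the Gaussian decay of $K_\infty$. The other claims follow. ∎

We now decompose the logarithm into scales. Define the smooth probability densities
$$\rho(x):=-\frac{\mathfrak K'(|x|)}{2\pi|x|},\qquad\rho_R:=R^{-2}\rho(\cdot/R),$$
and set
$$u_R(x):=-\int_0^R\mathfrak K(x/s)\frac{ds}s,\qquad \xi_R(y):=\sum_iu_R(\zeta_i-y)-\frac1\pi\int u_R .$$
Then $\Delta u_R=2\pi(\delta_0-\rho_R)$, so $u_R=\log|\cdot|-\rho_R*\log|\cdot|$. The function $u_R$ is nonpositive and supported in $\mathbb D_{R/2}$. Whenever $|y|+R\le\sqrt n$,
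$$\xi_R(y)=h(y)-\rho_R*h(y).\tag{3.2}$$
We denote $R\partial_R$ by a dot, and put $f_R:=\dot u_R=-\mathfrak K(\cdot/R)$ and $b_R:=\hat\rho_R$. Then
$$\hat u_R=-\frac{2\pi(1-b_R)}{|\mathbf k|^2},\qquad \hat f_R=\frac{2\pi\dot b_R}{|\mathbf k|^2}\le0 .\tag{3.3}$$
In particular $b_R$ is nonincreasing in $R$ and takes values in $[0,1]$.

**Lemma 3.2.** *We have $\mathbb E\xi_R(y)\ge0$, and $\mathbb Ee^{\lambda\xi_R(y)}\le CR^C$ for $-1\le\lambda\le8\beta$. Under the reduced Palm measure at $y$ of the infinite process, the mean of $e^{-2\xi_R(y)}$ is at most $C/R$.*

**Proof.** The first claim holds because $u_R\le0$ and $K_n(x,x)\le1/\pi$.

Write $u_R(x)=V(\log|x|^2)$, so that $0\le V'\le\frac12$, and let $V_j=V(\log\Gamma_j)$. Both $V_j$ and $\frac12\log\Gamma_j-V_j$ are nondecreasing functions of $\Gamma_j$. Convexity and Chebyshev's association inequality give, for $\lambda>-2j$,
$$\mathbb Ee^{\lambda(V_j-\mathbb EV_j)}\le\mathbb Ee^{\frac\lambda2(\log\Gamma_j-\mathbb E\log\Gamma_j)}=\exp\Big(\frac{\lambda^2}{8j}+O(j^{-2})\Big).$$
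For $j>R^2+|\lambda|$, we have $V_j=0$ unless $\Gamma_j\le j/4$, and $|V_j|\le\frac12\log^+(j/\Gamma_j)$. These indices contribute a bounded factor. Hence, for $\lambda>-2j_0$,
$$\mathbb E\exp\Big(\lambda\sum_{j\ge j_0}(V_j-\mathbb EV_j)\Big)\le C_\lambda R^{\lambda^2/4}.$$
By (c), the case $j_0=1$ is the bound for the infinite process. The case $j_0=2$, $\lambda=-2$ gives the Palm bound, because $e^{2\mathbb EV_1}\le CR^{-2}$.

For finite $n$ and $\lambda<0$, use domination. For $\lambda>0$, use the coupling and the bound $\xi_R\le CR^2\le C\varepsilon^2n$. The exceptional event is negligible if $\varepsilon$ is small. ∎

Our last input is an approximate integration by parts formula, proved in Appendix A. Let
$$\psi_y:=\bar\partial f_R(\cdot-y),\qquad\mathcal D_y:=\sum_i\psi_y(\zeta_i)\partial_{\zeta_i}.$$

**Proposition 3.3.** *There is a function $e_y$ of the eigenvalues, with $\|e_y\|_k\le C_kR^{-2/5}$ for every $k$, such that*
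$$\mathbb E[\dot\xi_R(y)H]=\mathbb E[\mathcal D_yH]+\mathbb E[e_yH]$$
*for every bounded Lipschitz function $H(\zeta_1,\dots,\zeta_n)$.*

## 4 Gaussian replacement of the mesoscopic scales

For a function $A\ge0$, let $\mathcal G[A]$ be a centered stationary Gaussian field whose covariance has Fourier transform $\pi A(\mathbf k)/|\mathbf k|^2$. Such fields are always taken independent of $X$ and of each other.

We use a parameter $\iota\in\{0,1\}$. When $\iota=1$, we take $L=\varepsilon\sqrt n$ and keep the macroscopic field
$$Y(x):=\mathrm{Fl}(U_x),\qquad U_x(\zeta):=(\rho_L*\log|\cdot|)(x-\Pi\zeta).$$
Here $\Pi$ is the nearest point projection onto $\mathbb D_{2\sqrt n}$. The function $U_x$ is a bump of scale $L$, and so are its derivatives $L^j\nabla_x^jU_x$.

Put
$$a_R:=1-b_R+\iota b_L,\qquad g_R:=\mathcal G[a_L^2-a_R^2].$$
Let $\omega$ be the probability density proportional to $\exp(-1/(1-|x|^2))$ on $\mathbb D$. Note that $\int\omega|\nabla\log\omega|^k<\infty$ for all $k$. For a bounded nonzero $\phi\ge0$ supported in $\mathbb D_{r\sqrt n}$, define
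$$Z_R:=\iint\phi(x)\,\omega(x-y)\exp\Big(\beta\big[g_R(x)+\iota Y(x)+\xi_R(y)\big]\Big)\,dx\,dy .\tag{4.1}$$
Since $g_L=0$, the variable $Z_L$ involves only the matrix.

**Proposition 4.1.** *Let $0\le\theta<1$, and let $\Phi\in C^2(\mathbb R)$ satisfy $|\Phi'(t)|+|\Phi''(t)|\le2e^{\theta t}$. Then for $2\le R\le L$,*
$$\big|R\partial_R\,\mathbb E\Phi(\log Z_R)\big|\le CR^{-1/3}\,\mathbb EZ_R^\theta ,$$
*where $C$ does not depend on $n,L,\phi,\Phi$.*

**Proof.** *Step 1: the derivative.* Let $\mathsf P(x,y)$ be the integrand of (4.1) divided by $Z_R$. Let $\langle\cdot\rangle$ average over independent samples $(x,y),(x',y')$ from $\mathsf P$. Derivatives of $\Phi$ are evaluated at $\log Z_R$. By (3.3), the covariance $\Sigma$ of $g_R$ satisfies
$$\dot\Sigma=f_R*(\delta_0-\rho_R+\iota\rho_L).$$
Gaussian integration by parts gives
$$R\partial_R\mathbb E\Phi=\beta\,\mathbb E\Phi'\langle\dot\xi_R(y)\rangle+\frac{\beta^2}2\mathbb E\Big[\Phi'\dot\Sigma(0)+(\Phi''-\Phi')\langle\dot\Sigma(x-x')\rangle\Big].$$
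Conditionally on $g_R$, apply Proposition 3.3 to $H=\Phi'\,\mathsf P(x,y)$ and integrate over $x,y$. This is allowed because $e^{\beta u_R}$ is $C^1$. With $\Theta_y(x',y'):=\mathcal D_y\big(\xi_R(y')+\iota Y(x')\big)$, we obtain
$$\begin{aligned}R\partial_R\mathbb E\Phi={}&\beta\,\mathbb E\Phi'\langle e_y\rangle+\beta^2\,\mathbb E\Phi'\big\langle\Theta_y(x,y)+\tfrac12\dot\Sigma(0)\big\rangle\\&+\beta^2\,\mathbb E(\Phi''-\Phi')\big\langle\Theta_y(x',y')+\tfrac12\dot\Sigma(x-x')\big\rangle .\end{aligned}\tag{4.2}$$

*Step 2: cancellation.* Write $\Theta_y(x',y')=\sum_iF(\zeta_i)-\psi_y(y')\,\partial\xi_R(y')$, where
$$F(\zeta):=\big(\psi_y(\zeta)-\psi_y(y')\big)\partial u_R(\zeta-y')+\iota\,\psi_y(\zeta)\,\partial U_{x'}(\zeta).$$
We have $|\psi_y|\le C/R$, $|\nabla\psi_y|\le C/R^2$ and $|\partial u_R(\zeta)|\le C/|\zeta|$. Thus $|F|\le CR^{-2}$, and its support has area $O(R^2)$. Lemma 3.1 gives $\|\mathrm{Fl}(F)\|_k\le C_k/R$.

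By (3.1), the mean of $\sum F(\zeta_i)$ equals $\frac1\pi\int F$ up to an exponentially small error. Since $\int\partial u_R=0$, integration by parts gives
$$\frac1\pi\int F=-\tfrac12(f_R-f_R*\rho_R)(y-y')-\tfrac\iota2(f_R*\rho_L)(y-x')=-\tfrac12\dot\Sigma(x-x')+O(1/R).$$

It remains to treat $-\psi_y(y')\partial\xi_R(y')$. In the one-sample term it vanishes, because $\psi_y(y)=0$. In the two-sample term we integrate by parts in $y'$ against $\omega(x'-y')e^{\beta\xi_R(y')}$. This replaces it by a deterministic quantity bounded by $CR^{-1}(1+|\nabla\log\omega(x'-y')|)$.

Hence (4.2) is bounded by $C\,\mathbb E[Z_R^\theta\langle e\rangle]$, where $e=e(x,y,x',y')\ge0$ does not depend on $g_R$ and satisfies
$$\|e\|_k\le C_kR^{-2/5}\big(1+|\nabla\log\omega(x'-y')|\big)\quad\text{for all }k.$$

*Step 3: the Gibbs average.* Let $\bar Z:=\int\phi\,e^{\beta g_R}$, and let $p$ be the probability measure with density $\phi(x)\omega(x-y)e^{\beta g_R(x)}/\bar Z$. Put
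$$w:=e^{\beta(\xi_R(y)+\iota Y(x))},\qquad\bar w:=\int w\,dp,$$
so that $Z_R=\bar Z\bar w$. Write $w'$ for the value of $w$ at $(x',y')$. We condition on $g_R$, which makes $p$ deterministic.

We use $\langle e\rangle\le\langle e^k\rangle^{1/k}$ and Hölder's inequality. With $s=(\theta k-2)/(k-1)$,
$$\mathbb E[\bar w^\theta\langle e\rangle]\le(\mathbb E\bar w^{s})^{1-1/k}\Big(\int\mathbb E[ww'e^k]\,dp^{\otimes2}\Big)^{1/k}.$$
By Lemmas 3.1 and 3.2, $\|w\|_4\le CR^C$. So the second factor is at most $C_kR^{C/k-2/5}$, with $C$ independent of $k$.

If $\theta=0$, then $s=-2/(k-1)$. Convexity and the same lemmas give $\mathbb E\bar w^s\le\sup_{x,y}\mathbb Ew^s\le CR^{C/k}$ for large $k$.

If $\theta>0$ and $k$ is large, then $0\le s\le\theta$. Jensen's inequality gives $\mathbb E\bar w^\theta\ge\exp(\theta\int\mathbb E\log w\,dp)\ge1$. So the first factor is at most $\mathbb E\bar w^\theta$.

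In both cases, a large fixed $k$ yields $\mathbb E[\bar w^\theta\langle e\rangle]\le CR^{-1/3}\mathbb E\bar w^\theta$. Multiplying by $\bar Z^\theta$ and averaging over $g_R$ finishes the proof. ∎

To use Theorem 2.5, we split $g_R$ into macroscopic, scale invariant and microscopic parts, as in [BeH2]. Let
$$t=\log(L/R),\qquad V_R:=\mathcal G[b_R(1-b_R)],\qquad Y':=\mathcal G[b_L(1-b_L)].$$
By (3.3), $\mathcal G[b_R-b_L]$ has the law of $S_t(\cdot/L)/\sqrt2$. Adding Fourier transforms of covariances gives
$$g_R+\mathcal G[2b_L(1-b_R)]\overset d=\tfrac1{\sqrt2}S_t(\cdot/L)+V_R+Y'\qquad(\iota=1),\tag{4.3}$$
$$g_R+Y'\overset d=\tfrac1{\sqrt2}S_t(\cdot/L)+V_R\qquad(\iota=0).\tag{4.4}$$
The covariance of $V_R$ is $-\frac12\rho_R*u_R$, which is smooth and compactly supported.

## 5 The Ginibre ensemble in the bulk

**Proposition 5.1.** *There is $C_\beta\in(0,\infty)$ such that, for Ginibre matrices and continuous $\phi\ge0$ with compact support in $\mathbb D$,*
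$$\lim_{n\to\infty}\mathbb Ee^{-Z[\phi]}=\mathcal L_\phi(C_\beta),\qquad\mathcal L_\phi(c):=\mathbb E\exp\Big(-c\int\phi^{\gamma/\beta}d\mathcal M_0\Big).$$

In this section $\iota=1$ and $L=\varepsilon\sqrt n$. By the central limit theorem of Rider and Virág [RV], the finite dimensional distributions of $Y(\sqrt n\,\cdot)$ converge to those of a smooth centered Gaussian field $\mathsf Y$. Its covariance is $-\frac12(\rho_\varepsilon*\rho_\varepsilon*\log|\cdot|)(z-z')$. By Lemma 3.1, $Y(\sqrt n\,\cdot)$ is equicontinuous in $L^2(\mathbb P)$.

We first replace the microscopic field by one of finite range. Let $\tau_K(t):=\min(\max(t,1/K),K)$. Take a unit rate Poisson process on $\mathbb R^2\times\mathbb R_+$, and regard each point as a disc of radius $K$ with an arrival time. Attach to each disc an independent copy of $\tau_K(e^{\beta\xi_R})$, built from the infinite Ginibre process. Let $w_K(y)$ be the value at $y$ of the copy attached to the first disc that covers $y$.

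The field $w_K$ is stationary, with range of dependence $2K$. Two points at distance $d$ use different discs with probability $O(d/K)$. We take $w_K$ independent of $\mathsf Y$.

**Lemma 5.2.** *Fix $R\geq 2$ and $s_0>0$. Then*
$$\lim_{K\to\infty}\limsup_{n\to\infty}\sup_{p,\,s}\Big|\mathbb Ee^{-s\int e^{\beta Y(x)}e^{\beta\xi_R(y)}dp}-\mathbb Ee^{-s\int e^{\beta\mathsf Y(x/\sqrt n)}w_K(y)\,dp}\Big|=0 .$$
*The supremum is over $0\le s\le s_0$ and over probability measures $p$ on $\{|x|\le r\sqrt n,\ |x-y|\le1\}$.*

**Proof.** Apply $\tau_A$ to both factors in each integrand. By Lemmas 3.1 and 3.2, this changes the integrals by $o_A(1)$ in $L^1(\mathbb P)$, uniformly in $n$, $p$ and $K\ge A$. The integrals are now bounded, so it suffices to compare their $m$-th moments for each fixed $m$. We show that
$$\mathbb E\prod_{i\le m}\tau_A(e^{\beta Y(x_i)})\,\tau_A(e^{\beta\xi_R(y_i)})\tag{5.1}$$
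is close to its counterpart, uniformly in the points.

Group the $y_i$ into clusters by joining those within distance $\sqrt K$. Let $O$ be the $\sqrt K/2$-neighborhood of one cluster. On $O$, each $U_{x_i}$ is within $O_K(n^{-1/2})$ of a constant. The total number of eigenvalues is fixed. Therefore $Y(x_i)$ is within $O_K(n^{-1/2})$, in $L^1$, of a function of the points outside $O$.

For large $K$, the factors $\xi_R(y_i)$ of the other clusters also depend only on points outside $O$. Those of the chosen cluster depend only on points within distance $R$ of it. By (b) and (3.1), the chosen cluster factors out of (5.1), with an error that vanishes as $n\to\infty$ and then $K\to\infty$.

Repeat this for each cluster, and then use (a) and the convergence of $Y$. We find that (5.1) is asymptotic to
$$\mathbb E\prod_i\tau_A\big(e^{\beta\mathsf Y(x_i/\sqrt n)}\big)\times\prod_{\text{clusters }\mathcal C}\mathbb E_\infty\prod_{i\in\mathcal C}\tau_A\big(e^{\beta\xi_R(y_i)}\big),$$
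where $\mathbb E_\infty$ refers to the infinite process.

The same holds for the counterpart. Indeed, each cluster uses a single disc, except with probability $O(K^{-1/2})$. Clusters on different discs are independent, and clusters on the same disc decouple by (b). ∎

**Proof of Proposition 5.1.** Let $\phi\ne0$ be supported in the interior of $\mathbb D_r$. In (4.1) use the weight $e^{\beta/4-\beta m_n}\phi(x/\sqrt n)$.

*Step 1: fixed $R$.* The second field on the left of (4.3) has variance $O(R^2/L^2)$, as do its derivatives at scale $L$. So it tends to zero uniformly in probability. Put $\alpha=\beta/\sqrt2$. Since $e^t=\varepsilon\sqrt n/R$,
$$\beta m_n=\alpha\big(2t-\tfrac34\log t\big)+\text{const}+o(1).$$
Consider
$$\tilde Z:=e^{\beta/4-\beta m_n}\int\phi(x/\sqrt n)\,e^{\beta g_R(x)+\beta\mathsf Y(x/\sqrt n)}\,(\omega*w_K)(x)\,dx .$$
We use (4.3), condition on $\mathsf Y$ and on $\mathsf Y':=Y'(\sqrt n\,\cdot)$, and apply Theorem 2.5 with
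$$W=\sqrt2\,V_R(R\,\cdot)+\alpha^{-1}\log(\omega*w_K)(R\,\cdot).$$
The law of $\mathsf Y'$ does not depend on $n$. The field $\mathsf Y+\mathsf Y'$ has covariance $-\frac12(\rho_\varepsilon*\log|\cdot|)(z-z')$, so its variance is constant. Adding $S_\infty(\cdot/\varepsilon)/\sqrt2$ gives the covariance $-\frac12\log|z-z'|$. Thus $e^{\gamma(\mathsf Y+\mathsf Y')}\mathcal M^S(\cdot/\varepsilon)$ is, in law on $\mathbb D_r$, a constant multiple of $\mathcal M_0$. Hence
$$\mathbb Ee^{-\tilde Z}\to\mathcal L_\phi(c_{R,K})$$
for some $c_{R,K}\in(0,\infty)$ that does not depend on $\phi$.

The same argument without $\mathsf Y$ and $w_K$ shows that $\log\bar Z$ is tight, with $\bar Z$ as in Section 4. Conditioning on $g_R$ and applying Lemma 5.2 with $s=\bar Z$, we get
$$\lim_{K\to\infty}\limsup_{n\to\infty}\big|\mathbb Ee^{-Z_R}-\mathcal L_\phi(c_{R,K})\big|=0.\tag{5.2}$$
Moreover $\log Z_R$ is tight, because $\bar w$ has a bounded mean and a bounded negative moment.

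*Step 2: from $Z_R$ to $Z[\phi]$.* Proposition 4.1 with $\theta=0$ and $\Phi(t)=\exp(-se^t)$ gives
$$\sup_{s>0}\big|\mathbb Ee^{-sZ_L}-\mathbb Ee^{-sZ_R}\big|\le CR^{-1/3}.\tag{5.3}$$
Since $R$ is arbitrary, $\log Z_L$ is tight.

By (3.1) and Newton's theorem, $\mathbb Eh$ is constant in the bulk up to an exponentially small error. Also
$$\mathbb Eh(0)=\frac12\sum_{j\le n}\mathbb E\log(\Gamma_j/n)+\frac n2\to\frac14 .$$
All eigenvalues lie in $\mathbb D_{2\sqrt n}$ with overwhelming probability. So $h=\xi_L+Y+\frac14+o(1)$ uniformly on the region of integration, with probability tending to one. Lemma 3.1 and the Sobolev inequality give $\sup|\nabla Y|\to0$ in probability.

Therefore $Z_L=(1+o(1))Z[\phi_n]$, where $\phi_n$ is the mollification of $\phi$ at scale $n^{-1/2}$. We have $\phi_n\to\phi$ uniformly. By tightness for a slightly larger test function, $Z_L-Z[\phi]\to0$ in probability.

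*Step 3: conclusion.* By (5.2) and (5.3),
$$\limsup_{K\to\infty}\limsup_{n\to\infty}\big|\mathbb Ee^{-Z[\phi]}-\mathcal L_\phi(c_{R,K})\big|\le CR^{-1/3}.$$
So $\mathbb Ee^{-Z[\phi]}$ converges, and by tightness its limit lies in $(0,1)$. The map $\mathcal L_\phi$ is a decreasing homeomorphism of $(0,\infty)$ onto $(0,1)$. Hence $c_{R,K}$ approaches a constant $C_\beta\in(0,\infty)$, as $K\to\infty$ and then $R\to\infty$, and the limit is $\mathcal L_\phi(C_\beta)$. The constant does not depend on $\phi$ because $c_{R,K}$ does not. By injectivity of $\mathcal L_\phi$, it does not depend on $r$ or $\varepsilon$ either. ∎

## 6 The Ginibre ensemble near the edge

**Proposition 6.1.** *We have $\mathcal M_0(\mathbb D)<\infty$ a.s. For Ginibre matrices and admissible $v$,*
$$\lim_{n\to\infty}\mathbb Ee^{-Z[v]}=\mathbb E\exp\Big(-C_\beta\int e^{-\gamma f}d\mathcal M_0\Big).$$

**Proof.** By Proposition 5.1 and Lemma 2.7, it suffices to show that
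$$Z\big[\mathbf 1\{n^{-1/10}\le1-|z|\le d_0\}\big]\to0\tag{6.1}$$
in probability, as $n\to\infty$ and then $d_0\to0$. Indeed, $Z[v]$ is then tight, and both claims follow by letting compactly supported test functions increase to $v\mathbf 1_{\mathbb D}$.

Let $d\in[n^{-1/10}/2,d_0]$ be dyadic. Put $A_d=\{d\le1-|z|\le2d\}$ and $L=d\sqrt n/10$. Cover $\sqrt nA_d$ by $O(1/d)$ discs $B$ of radius $L$ with centers in it. By (a), we may assume that the finite and infinite processes agree on all the discs $3B$, for all $d$ at once. By (3.2), on $B$,
$$h=\xi_L+\rho_L*\xi_L+\rho_L*\rho_L*h .\tag{6.2}$$
We bound the three terms in turn.

*The first term.* Let $\theta=2.8/\beta$ and $I_B=\int_Be^{\beta(\xi_L-m_{L^2})}$. We claim that $\mathbb E_\infty I_B^\theta\le C$. By stationarity, we may center $B$ at $0$. By (a) and Fatou's lemma, we may then work with a Ginibre matrix of arbitrarily large size.

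Apply Proposition 4.1 with $\iota=0$, $\Phi(t)=e^{\theta t}$, and weight $e^{-\beta m_{L^2}}\mathbf 1_{\mathbb D_{L+1}}$. Gronwall's inequality, concavity and Lemma 3.2 give
$$\mathbb EI_B^\theta\le\mathbb EZ_L^\theta\le C\,\mathbb EZ_2^\theta\le C\,\mathbb E\bar Z^\theta,$$
where $\bar Z$ is built from $g_2$. Adding $Y'$ to $g_2$ increases $\mathbb E\bar Z^\theta$, since $\bar Z^\theta$ is a convex function of the field. Now use (4.4) and average out $V_2$ by concavity. The result is at most $C\,\mathbb E\nu_t(\mathbb D_2)^\theta$, with $W=0$ and $\alpha=\beta/\sqrt2$. Since $\theta\alpha<2$, Lemma 2.6 proves the claim.

*The second term.* At each point, $\rho_L*\xi_L$ and its derivatives at scale $L$ are fluctuations of bumps of scale $L$. By Lemma 3.1, the Sobolev inequality and Jensen's inequality, $\sup_B|\rho_L*\xi_L|$ has bounded exponential moments of every order under $\mathbb E_\infty$.

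*The third term.* Tilt the finite process by $\prod_i|\zeta_i-y|^2$. The result is determinantal, and its kernel projects onto the polynomials of degree at most $n$ that vanish at $y$. It is dominated by the reduced Palm measure at $y$ of the infinite process, and $e^{-2\xi_L(y)}$ is increasing in the configuration. Lemmas 2.7 and 3.2 thus give, for $y\in2B$,
$$\mathbb Ee^{2\rho_L*h(y)}=\mathbb E\big[e^{2h(y)}e^{-2\xi_L(y)}\big]\le3\sqrt n\cdot\frac CL\le\frac Cd .$$
By Jensen's inequality,
$$\mathbb E\sup_Be^{2\rho_L*\rho_L*h}\le CL^{-2}\int_{2B}\mathbb Ee^{2\rho_L*h}\le C/d.$$

We now take a union bound over $B$. Outside an event of probability $Cd^{0.04}$, the third term of (6.2) is at most $1.02\log(1/d)$ and the second is at most $0.01\log(1/d)$, on every $B$. Also $m_n-m_{L^2}=\sqrt2\log(1/d)+O(1)$. Outside the exceptional event, therefore,
$$Z[\mathbf 1_{A_d}]^\theta\le Cd^{\,2.8(\sqrt2-1.03)}\sum_BI_B^\theta .$$
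The right side has mean at most $Cd^{0.07}$. Summing over dyadic $d\le d_0$ proves (6.1). ∎

## 7 General ensembles; comparison

We return to the original length scale and put $q=\beta/2$. For $\eta\ge0$ define
$$T(z):=\log\det(X^{z*}X^z+\eta^2)-2n\varphi(z),\qquad Z_\eta[v]:=ne^{-\beta m_n}\int v\,e^{qT}d^2z ,$$
so that $Z_0=Z$. For $\eta>0$, let $\langle\cdot\rangle$ average over independent samples $z,w$ from the probability density $p\propto ve^{qT}$.

Set
$$\mathsf R:=\eta^2(X^{z*}X^z+\eta^2)^{-1},\qquad\mathsf A:=(X^{z*}X^z+\eta^2)^{-1}X^{z*},\qquad Q:=\mathsf AX=I-\mathsf R+z\mathsf A .$$
The matrix $\mathsf A$ is the lower left block of $G^z(i\eta)$, and $\mathsf R$ is $-i\eta$ times the lower right block. Writing $\partial_{ab}=\partial/\partial X_{ab}$, we have
$$\partial_{ab}T=\mathsf A_{ba},\qquad\partial_{cd}\mathsf A_{ba}=-\mathsf A_{bc}\mathsf A_{da},\qquad\operatorname{Tr}Q=n\sigma(z)-\operatorname{Tr}\mathsf R-z\,\partial_zT .\tag{7.1}$$
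Finally, let $\Lambda:=1+\sup_{|z|\le2}\max_{i,j}|G^z_{ij}(i\eta)|$.

### 7.1 Regularization

**Lemma 7.1.** *Let $X$ be any matrix and $\eta>0$. Let $v$ be admissible, with $\|f\|_\infty+\operatorname{Lip}f\le C\log n$. Then*
$$p\le Cn,\qquad p(z)\le n^Ce^{-\sqrt n(|z|-1)}\ \text{ for }|z|\ge1,\qquad\langle|\nabla T|^2\rangle\le Cn .\tag{7.2}$$
*If $n^{-2}\le\eta\le n^{-1}$, then also*
$$\Big\langle\big|\tfrac1n\operatorname{Tr}Q^z-\sigma(z)\big|^2\Big\rangle^{1/2}+\frac{|\langle\operatorname{Tr}(Q^z)^2\rangle|}{n^2}+\frac{\langle|\operatorname{Tr}Q^zQ^w|\rangle}{n^2}\le\frac{C\Lambda^2}{\sqrt n}.\tag{7.3}$$

**Proof.** We have $\Delta T\ge-4n$ and $|\nabla\log v|\le C\sqrt n$. The first bound in (7.2) follows as in (2.5). The second follows from the first and the maximum principle outside the unit disc. For the third, integration by parts gives
$$q\langle|\nabla T|^2\rangle=-\langle\Delta T\rangle-\langle\nabla\log v\cdot\nabla T\rangle\le4n+C\sqrt n\,\langle|\nabla T|^2\rangle^{1/2}.$$

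In (7.3), the region $|z|>2$ is negligible by (7.2), since $\|G^z\|\le n^2$. For $|z|\le2$, the entries of $\mathsf A$ are at most $\Lambda$ and those of $\mathsf R$ are at most $\Lambda/n$. The first term of (7.3) is then bounded by (7.1) and (7.2). Moreover,
$$\operatorname{Tr}Q^zQ^w=zw\operatorname{Tr}\mathsf A^z\mathsf A^w+O(n\Lambda^2).$$

For the second term, note that $\operatorname{Tr}\mathsf A^2=-\partial_z^2T-2n\partial_z^2\varphi$, and that $\partial_z^2\varphi$ is bounded. Integration by parts and (7.2) give
$$\langle z^2\partial_z^2T\rangle=-\big\langle\big(2z+z^2(q\,\partial_zT+\partial_z\log v)\big)\partial_zT\big\rangle=O(n).$$

For the third term, let $\tilde{\mathsf R}=\eta^2(X^zX^{z*}+\eta^2)^{-1}$, whose entries are also at most $\Lambda/n$. Then
$$(w-z)\mathsf A^z\mathsf A^w=\mathsf A^z(X^z-X^w)\mathsf A^w=(I-\mathsf R^z)\mathsf A^w-\mathsf A^z(I-\tilde{\mathsf R}^w).$$
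Hence $|\operatorname{Tr}\mathsf A^z\mathsf A^w|\le Cn\Lambda^2/|z-w|$. Since $p\le Cn$, we have $\langle|z-w|^{-1}\rangle\le C\sqrt n$, and (7.3) follows. ∎

Fix a small $\delta>0$, and let $\eta_*:=n^{-1-\delta}$.

**Lemma 7.2.** *For Ginibre matrices, admissible $v$ and $0\le\eta\le\eta_*$, we have $Z_\eta[v]-Z_0[v]\to0$ in probability.*

**Proof.** Let $\theta=\delta/q$, and let $\lambda_i$ be the singular values of $X^z$. Direct differentiation gives
$$\sum_{a,b}\partial_{ab}\bar\partial_{ab}T=\Big(\sum_i\frac\eta{\lambda_i^2+\eta^2}\Big)^2,\qquad\sum_{a,b}|\partial_{ab}T|^2=\sum_i\frac{\lambda_i^2}{(\lambda_i^2+\eta^2)^2}.$$
The sum of these two quantities is at least $\partial_{\eta^2}T=\sum_i(\lambda_i^2+\eta^2)^{-1}$. Using $|\langle\partial_{ab}T\rangle|^2\le\langle|\partial_{ab}T|^2\rangle$, we get
$$\sum_{a,b}\partial_{ab}\bar\partial_{ab}Z_\eta^\theta\ge\delta Z_\eta^\theta\sum_{a,b}\big\langle\partial_{ab}\bar\partial_{ab}T+\delta|\partial_{ab}T|^2\big\rangle\ge\delta\,\partial_{\eta^2}Z_\eta^\theta .$$
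By Gaussian integration by parts, the left side has mean $n\delta\,\mathbb E[Z_\eta^\theta\langle\operatorname{Tr}Q\rangle]$. By (7.1) and (7.2), $\operatorname{Re}\langle\operatorname{Tr}Q\rangle\le Cn$ for all $\eta>0$. Gronwall's inequality gives $\mathbb EZ_\eta^\theta\le e^{Cn^2\eta^2}\mathbb EZ_0^\theta$.

By Lemma 2.7, $\mathbb EZ_0^\theta\le n^\delta$. Hence $0\le\mathbb E[Z_\eta^\theta-Z_0^\theta]\le Cn^{-\delta}$. Since $Z_0[v]$ is tight, the claim follows. ∎

### 7.2 The fourth cumulant term

Let $X$ be a complex i.i.d. matrix, and let $X_t$ be the Ornstein–Uhlenbeck flow started from it. Thus $X_t\overset d=e^{-t/2}X+\sqrt{1-e^{-t}}\,X^{\rm Gin}$, with $X^{\rm Gin}$ an independent Ginibre matrix. This is an i.i.d. matrix with fourth cumulant $\kappa_t=e^{-2t}\kappa$. For admissible $v$ and $\eta\in\{\eta_*,\eta_*/2\}$, define
$$F:=\exp\Big(-Z_\eta\big[v\,e^{q(\mathsf a\sigma+\mathsf b\sigma^2)}\big]\Big),\qquad\mathcal L_t(\mathsf a,\mathsf b):=\mathbb EF(X_t).$$
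We write $A\simeq B$ if $A-B=O(n^{-1/2+C\delta})$, where $C$ is an absolute constant.

**Proposition 7.3.** *Uniformly in $t\ge0$ and $|\mathsf a|,|\mathsf b|\le\log n$,*
$$\partial_t\mathcal L_t\simeq\tfrac12(\partial_t\kappa_t)\,(\partial_{\mathsf a}^2-\partial_{\mathsf b})\mathcal L_t .$$

**Proof.** We drop the index $t$ from $X_t$, and write $Z$ for the partition function in $F$. The weight in $F$ satisfies the assumption of Lemma 7.1.

*Step 1: cumulant expansions.* A derivative of $T$ of order $k$ in the matrix entries is a sum of products of $k$ entries of $G^z$. Since $Z^je^{-Z}$ is bounded, (7.2) shows that the $k$-th derivatives of $F$ are $O(\Lambda^k)$.

We always have $\Lambda\le1+1/\eta$, and by (2.4), $\Lambda\le n^{3\delta}$ with overwhelming probability. By a resolvent expansion, the latter bound persists, up to a constant, when one or two entries of $X$ are changed by at most $n^{-1/2+\delta}$. So Taylor and cumulant expansions apply to any derivative $H$ of $F$, with the usual remainders.

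In particular,
$$\mathbb E[X_{ab}H]=\tfrac1n\mathbb E[\bar\partial_{ab}H]+O(n^{-3/2+C\delta}),\tag{7.4}$$
and for two different entries,
$$n^2\,\mathbb E[X_{ab}X_{cd}H]\simeq\mathbb E[\bar\partial_{ab}\bar\partial_{cd}H].\tag{7.5}$$
For a monomial $\mathsf D$ in the derivatives, write $[\mathsf D]:=\mathbb E\,\mathsf DF$. The law of $X$ and the function $F$ are invariant under conjugation by permutations, so $[\mathsf D]$ does not change when indices are relabeled. Let $\kappa_{jk}(t)$ be the joint cumulants of $\sqrt nX_{12}$ and its conjugate. Itô's formula and the cumulant expansion give
$$\partial_t\mathcal L_t\simeq\sum_{3\le j+k\le4}\frac{\partial_t\kappa_{jk}}{j!\,k!}\,n^{2-(j+k)/2}\,[\partial_{12}^j\bar\partial_{12}^k].\tag{7.6}$$
The $n$ diagonal entries and the terms of order five are absorbed in the error.

*Step 2: unitary invariance.* The function $F$ is invariant under $X\mapsto UXU^*$. It is therefore annihilated by the complexified generators
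$$D_{ac}:=\sum_j\big(X_{cj}\partial_{aj}-X_{ja}\partial_{jc}-\bar X_{aj}\bar\partial_{cj}+\bar X_{jc}\bar\partial_{ja}\big).$$
Apply (7.4) and its conjugate to each summand of $\mathbb E\,D_{ac}\mathsf DF$. The main terms cancel in pairs, so $\mathbb E\,D_{ac}\mathsf DF\simeq0$. Since $D_{ac}F=0$, this says that
$$\mathbb E\,(D_{ac}\mathsf D-\mathsf DD_{ac})F\simeq0 .\tag{7.7}$$
The commutator acts as a derivation on monomials, according to the rules
$$\partial_{ij}\mapsto-\delta_{ic}\partial_{aj}+\delta_{ja}\partial_{ic},\qquad\bar\partial_{ij}\mapsto\delta_{ia}\bar\partial_{cj}-\delta_{jc}\bar\partial_{ia}.$$
For $a=c$ it multiplies $\mathsf D$ by an integer, which we call the *charge* of $\mathsf D$ at $a$. Thus $[\mathsf D]\simeq0$ whenever some charge is nonzero. This removes the fourth order terms of (7.6) with $j\ne k$.

Next let $\mathsf D=\partial_{12}^j\bar\partial_{12}^k$ with $j+k=3$. Its charge at $1$ is nonzero. Expand $\mathbb E\,D_{11}\mathsf DF$ one order further than in (7.4). Up to $O(n^{-1+C\delta})$, we obtain $O(n)$ terms of the form $O(n^{-3/2})\,[\mathsf D'\mathsf D]$. Here $\mathsf D'$ is a cubic monomial in the derivatives with respect to a single entry $X_{1l}$ or $X_{l1}$, and $l\notin\{1,2\}$. Each such $\mathsf D'\mathsf D$ has odd charge at $l$. Hence $[\mathsf D]=O(n^{-1+C\delta})$, and the third order terms of (7.6) are negligible.

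Finally, apply (7.7) with $D_{13}$ to $\partial_{12}\partial_{32}\bar\partial_{12}^2$, and with $D_{42}$ to $\partial_{12}\partial_{34}\bar\partial_{12}\bar\partial_{32}$. This gives
$$[\partial_{12}^2\bar\partial_{12}^2]\simeq2[\partial_{12}\partial_{32}\bar\partial_{12}\bar\partial_{32}]\simeq2(c_1+c_2),$$
where
$$c_1:=[\partial_{12}\partial_{34}\bar\partial_{14}\bar\partial_{32}],\qquad c_2:=[\partial_{12}\partial_{34}\bar\partial_{12}\bar\partial_{34}].$$
As $\kappa_{22}=\kappa_t$, we conclude that $\partial_t\mathcal L_t\simeq\frac12(\partial_t\kappa_t)(c_1+c_2)$.

*Step 3: evaluation.* Average over the four indices and use (7.5). Tuples with coinciding indices are negligible, so
$$c_1\simeq\frac1{n^2}\sum_{a,b,c,d}\mathbb E\,X_{ad}X_{cb}\,\partial_{ab}\partial_{cd}F,\qquad c_2\simeq\frac1{n^2}\sum_{a,b,c,d}\mathbb E\,X_{ab}X_{cd}\,\partial_{ab}\partial_{cd}F .$$
By (7.1),
$$\partial_{ab}\partial_{cd}F=F\Big\{q^2Z^2\langle\mathsf A_{ba}\rangle\langle\mathsf A_{dc}\rangle-Z\big\langle q^2\mathsf A_{ba}\mathsf A_{dc}-q\,\mathsf A_{bc}\mathsf A_{da}\big\rangle\Big\}.$$
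Summing over the indices gives
$$c_1\simeq n^{-2}\,\mathbb EF\Big\{q^2Z^2\langle\operatorname{Tr}Q^zQ^w\rangle-q^2Z\langle\operatorname{Tr}Q^2\rangle+qZ\langle(\operatorname{Tr}Q)^2\rangle\Big\},$$
$$c_2\simeq n^{-2}\,\mathbb EF\Big\{q^2Z^2\langle\operatorname{Tr}Q\rangle^2-q^2Z\langle(\operatorname{Tr}Q)^2\rangle+qZ\langle\operatorname{Tr}Q^2\rangle\Big\}.$$
By (7.3),
$$c_1\simeq\mathbb E\big[F\,qZ\langle\sigma^2\rangle\big]=-\partial_{\mathsf b}\mathcal L_t,\qquad c_2\simeq\mathbb E\big[F\,q^2\big(Z^2\langle\sigma\rangle^2-Z\langle\sigma^2\rangle\big)\big]=\partial_{\mathsf a}^2\mathcal L_t .$$
This proves the proposition. ∎

### 7.3 Proof of Theorem 2.3

Fix $\delta$ so small that the error in Proposition 7.3 is $O(n^{-1/4})$. By (2.1) and Proposition 6.1, $\mathcal N_\kappa(\mathbb D)<\infty$ a.s. for every $\kappa\ge-1$. Put
$$\mathcal L^*(\mathsf a):=\mathbb E\exp\Big(-C_\beta\int e^{-\gamma f+\gamma\mathsf a\sigma/2}\,d\mathcal N_\kappa\Big).$$

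*Step 1: the regularized partition function.* Let $s=\max(\kappa,0)$, and let $\mathsf g$ be a standard Gaussian. By Proposition 7.3 and the heat equation, the function
$$t\mapsto\mathbb E\,\mathcal L_t\Big(\mathsf a+\sqrt{s-\kappa_t}\,\mathsf g,\ \tfrac12(\kappa_t-\kappa)\Big)$$
has derivative $O(n^{-1/4})$. Large values of $\mathsf g$ are negligible here, since all derivatives of $F$ are bounded by powers of $n$.

At $t=20\log n$, we may replace $X_t$ by a Ginibre matrix, using the deterministic bound on $\nabla F$. Proposition 6.1, Lemma 7.2 and (2.1) then give, for every $\mathsf a$,
$$\lim_{n\to\infty}\mathbb E\,\mathcal L_0\big(\mathsf a+\sqrt{s-\kappa}\,\mathsf g,0\big)=\mathbb E\,\mathcal L^*\big(\mathsf a+\sqrt{s-\kappa}\,\mathsf g\big).$$
The functions $\mathcal L_0(\cdot,0)$ are uniformly bounded and uniformly Lipschitz. Gaussian convolution is injective on bounded continuous functions. So every subsequential limit equals $\mathcal L^*$, and in particular $\mathbb Ee^{-Z_\eta[v]}\to\mathcal L^*(0)$.

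*Step 2: removing the regularization.* Adding constants to $f$, we see that $Z_{\eta_*}[v]$ and $Z_{\eta_*/2}[v]$ converge to the same law on $(0,\infty)$. Since $Z_{\eta_*/2}\le Z_{\eta_*}$, their ratio tends to $1$ in probability.

Let $x_i=\eta_*^2/\lambda_i^2$, where $\lambda_i$ are the singular values of $X^z$, and take Gibbs averages at $\eta=\eta_*$. Then
$$\frac{Z_{\eta_*/2}}{Z_{\eta_*}}=\Big\langle\prod_i\Big(\frac{1+x_i/4}{1+x_i}\Big)^q\Big\rangle,\qquad\frac{Z_0}{Z_{\eta_*}}=\Big\langle\prod_i(1+x_i)^{-q}\Big\rangle .$$
The first product is at most $1$, and it is close to $1$ only if $\sum x_i$ is small. In that case the second product is also close to $1$. Hence $Z_0/Z_{\eta_*}\to1$ in probability.

By Lemma 2.7, the theorem now holds for $\phi=e^{-\beta f}$. The general case follows by uniform approximation and tightness. ∎

### 7.4 Proof of Theorem 2.2

Let $f$ be bounded and Lipschitz, and set
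$$M:=\max_{\overline{\mathbb D}}(h_n-f)-m_n,\qquad F_\beta:=\frac1\beta\log\Big(n\int_{\mathbb D}e^{\beta(h_n-f-m_n)}d^2z\Big).$$
By Theorem 2.3, $F_\beta$ is tight for each $\beta>\gamma$. For $\beta>3$ we have the deterministic bound
$$F_\beta\le\big(1-\tfrac3\beta\big)M+\tfrac3\beta F_3 .\tag{7.8}$$
Taking $\beta=6$ shows that $M$ is bounded below in probability. By Lemma 2.7, with probability tending to one, $M=\sup_{\mathbb C}(h_n-f)-m_n$ and the maximum is attained in $\{|z|<1-n^{-1/10}\}$. On this event, (2.5) gives
$$M\le F_\beta+\beta^{-1}\log\beta+o(1).$$
So $M$ is tight. Together with (7.8), this shows that $F_\beta-M\to0$ in probability, as $n\to\infty$ and then $\beta\to\infty$.

Let $\mathsf G$ be an independent standard Gumbel variable. By Theorem 2.3,
$$\mathbb P\big(F_\beta+\mathsf G/\beta\le x\big)=\mathbb E\exp\big(-e^{\beta(F_\beta-x)}\big)\longrightarrow\mathbb E\exp\Big(-C_\beta e^{-\gamma x}\int e^{-\gamma f}d\mathcal N_\kappa\Big).$$
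The right side is the distribution function of $\gamma^{-1}\big(\mathsf G+\log C_\beta+\log\int e^{-\gamma f}d\mathcal N_\kappa\big)$. As $\beta\to\infty$, these laws must converge to every subsequential limit law of $M$. Therefore $C_\beta\to C_*\in(0,\infty)$, and (2.3) holds.

Taking $f$ constant gives (2.2) for $r\ge1$. For $r<1$, let $f_{r,A}:=A\min(1,A\operatorname{dist}(\cdot,\mathbb D_r))$. Then
$$\sup_{\mathbb D_r}h_n\le\sup_{\mathbb C}\,(h_n-f_{r,A}),\qquad\sup_{\mathbb C}\,(h_n-f_{r-1/A,A})\le\max\Big(\sup_{\mathbb D_r}h_n,\ \sup_{\mathbb C}h_n-A\Big).$$
Apply (2.3) and let $A\to\infty$. Since $\mathcal N_\kappa$ does not charge $\{|z|=r\}$, we obtain (2.2). ∎

## Appendix A: Proof of Proposition 3.3

Write $f=f_R(\cdot-y)$, $\psi=\bar\partial f$, $\varrho(x)=K_n(x,x)$, and
$$J(x,x'):=\frac{\psi(x)-\psi(x')}{x-x'}.$$
Integration by parts against the eigenvalue density gives the Ward identity $\mathbb E\mathcal D_yH=-\mathbb E[\mathcal WH]$, where
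$$\mathcal W=\sum_i\partial\psi(\zeta_i)+\frac12\sum_{i\ne j}J(\zeta_i,\zeta_j)-\sum_i\bar\zeta_i\psi(\zeta_i).$$
In particular $\mathbb E\mathcal W=0$. Let $\mu=\sum\delta_{\zeta_i}-\varrho\,dx$, and let $\mathcal Q[J]=\iint_{x\ne x'}J\,d\mu\,d\mu$. By (3.1), Newton's theorem and the Cauchy–Pompeiu formula,
$$\int J(x,x')\varrho(x')\,dx'=\bar x\psi(x)-f(x)+O(e^{-cn})$$
uniformly in $x$. Hence
$$\mathcal W=-\dot\xi_R(y)+e_y,\qquad e_y=\mathrm{Fl}(\partial\bar\partial f)+\tfrac12\big(\mathcal Q[J]-\mathbb E\mathcal Q[J]\big)+O(e^{-cn}).$$
The first term of $e_y$ is $O(R^{-2})$ in every $L^k$, by Lemma 3.1.

Let $\ell=R^{1/5}$. Using a smooth partition of unity in $|x-x'|$, write $J=J_0+\sum_sJ_s$. Here $J_0$ is supported in $|x-x'|\le2\ell$, and $J_s$ is supported in $s\le|x-x'|\le4s$, for $s=2^j\ell$ and $j\ge0$.

*Far part.* For $s\le R$, the derivatives of $J_s$ of order $m$ are $O(R^{-2}s^{-m})$. Split $J_s$ smoothly into $O(R^2/s^2)$ pieces, each supported in a product of two squares of side comparable to $s$. Expand each piece in a Fourier series, multiplied by smooth cutoffs in $x$ and $x'$. The piece becomes $R^{-2}$ times an absolutely summable combination of products of two bumps of scale $s$. Lemma 3.1 gives $\|\mathcal Q[J_s]\|_k\le C_ks^{-2}$.

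For $s>R$, treat the terms containing $\psi(x)$ and $\psi(x')$ separately. Each is $(Rs)^{-1}$ times an absolutely summable combination of products of a bump of scale $R$ and a bump of scale $s$. So $\|\mathcal Q[J_s]\|_k\le C_k(Rs)^{-1}$. The far part is therefore $O(\ell^{-2})=O(R^{-2/5})$ in $L^k$.

*Near part.* We have $|J_0|\le CR^{-2}$. Up to a constant, $\mathcal Q[J_0]=\sum_\square N_\square$, a sum over $O(R^2)$ unit squares, where
$$N_\square=\sum_{\zeta_i\in\square}\Big(\sum_{j\ne i}J_0(\zeta_i,\zeta_j)-2\int J_0(\zeta_i,x')\varrho(x')\,dx'\Big).$$
The variable $N_\square$ depends only on the points within distance $2\ell$ of $\square$. The $m$-point correlation functions are at most $\pi^{-m}$, so $\|N_\square\|_k\le C_kR^{-2}\ell^2$.

Expand the $2k$-th moment of $\sum(N_\square-\mathbb EN_\square)$. Suppose that one square in a tuple is at distance more than $10\ell$ from all the others. By (b), (3.1) and Davydov's covariance inequality, that tuple contributes $O(e^{-c\ell^2}+e^{-cn})$, which is negligible. There are $O((R^2\ell^2)^k)$ other tuples. Hence
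$$\|\mathcal Q[J_0]-\mathbb E\mathcal Q[J_0]\|_{2k}\le C_kR^{-2}\ell^2\cdot R\ell=C_kR^{-2/5}.\qquad∎$$

## Appendix B: Proof of Lemma 2.6

Let $I_t=\nu_t([0,1]^2)$. By Theorem 2.5, there is $K$ with $\sup_{t\ge1}\mathbb P(I_t>K)<1/4$. Fix $0<a<2$ and a small $\epsilon>0$.

The subcritical chaos $e^{aS_s-a^2s/2}dx$ has an a.s. positive limit on open sets. Its expected mass on $\{|S_s-as|>\epsilon s\}$ in the unit square tends to zero. The oscillation of $S_s$ on squares of side $e^{-s}$ is uniformly $O(\sqrt s)$, with probability tending to one. So for large $s$, with probability at least $1/2$, the unit square contains
$$N:=\big\lceil e^{(2-a^2/2-3\epsilon)s}\big\rceil$$
squares of side $e^{-s}$, at mutual distance at least $e^{-s}$, on which $S_s\ge(a-2\epsilon)s$.

Given $S_s$, the field $S_{s+t}-S_s$ produces independent copies $I_t^{(1)},\dots,I_t^{(N)}$ of $I_t$ on these squares, and
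$$I_{s+t}\ge e^{-\alpha(2-a+2\epsilon)s}\max_jI_t^{(j)}.$$
Let $p=\mathbb P\big(I_t>Ke^{\alpha(2-a+2\epsilon)s}\big)$. The choice of $K$ forces $1-(1-p)^N\le1/2$, so $p\le1/N$, uniformly in $t\ge1$.

Finally, $(2-a^2/2)/(2-a)=1+a/2$ tends to $2$ as $a\to2$. Choosing $a$ and then $\epsilon$ suitably, we get $\sup_{t\ge1}\mathbb P(I_t>e^{\alpha y})\le C_\lambda e^{-\lambda y}$ for every $\lambda<2$. This proves the lemma. ∎

## References

[ABB] L.-P. Arguin, D. Belius, P. Bourgade. Maximum of the characteristic polynomial of random unitary matrices. *Comm. Math. Phys.* 349 (2017).

[AEK1] J. Alt, L. Erdős, T. Krüger. Local inhomogeneous circular law. *Ann. Appl. Probab.* 28 (2018).

[AEK2] J. Alt, L. Erdős, T. Krüger. Spectral radius of random matrices with independent entries. *Probab. Math. Phys.* 2 (2021).

[AHM] Y. Ameur, H. Hedenmalm, N. Makarov. Random normal matrices and Ward identities. *Ann. Probab.* 43 (2015).

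[BaH] R. Bauerschmidt, M. Hofstetter. Maximum and coupling of the sine-Gordon field. *Ann. Probab.* 50 (2022).

[BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. *Adv. Theor. Math. Phys.* 23 (2019).

[BD] J. Breuer, M. Duits. The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles. *Adv. Math.* 265 (2014).

[BDHK] P. Bourgade, G. Dubach, L. Hartung, A. Keles. Fisher–Hartwig asymptotics for non-Hermitian normal matrices. Preprint (2025).

[BeH1] F. Bertacco, M. Hairer. How does the supercritical GMC converge? arXiv:2504.06956.

[BeH2] F. Bertacco, M. Hairer. Uniqueness of supercritical Gaussian multiplicative chaos. arXiv:2504.07552.

[BLZ] P. Bourgade, P. Lopatto, O. Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. *Geom. Funct. Anal.* 35 (2025).

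[BoH] P. Bourgade, J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

[CES] G. Cipolloni, L. Erdős, D. Schröder. Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices. *Comm. Pure Appl. Math.* 76 (2023).

[CFG] Y. Cai, X. Fang, F. Guo. Critical characteristic-polynomial chaos for complex iid matrices. arXiv:2611.01794.

[CL1] G. Cipolloni, B. Landon. Maximum of the characteristic polynomial of i.i.d. matrices. *Comm. Pure Appl. Math.* 78 (2025).

[CL2] G. Cipolloni, B. Landon. Gaussian multiplicative chaos for i.i.d. matrices. arXiv:2605.29962.

[CMN] R. Chhaibi, T. Madaule, J. Najnudel. On the maximum of the CβE field. *Duke Math. J.* 167 (2018).

[FHK] Y. Fyodorov, G. Hiary, J. Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. *Phys. Rev. Lett.* 108 (2012).

[Go] A. Goldman. The Palm measure and the Voronoi tessellation for the Ginibre process. *Ann. Appl. Probab.* 20 (2010).

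[JSW] J. Junnila, E. Saksman, C. Webb. Decompositions of log-correlated fields with applications. *Ann. Appl. Probab.* 29 (2019).

[Ko] E. Kostlan. On the spectra of Gaussian matrices. *Linear Algebra Appl.* 162–164 (1992).

[La] G. Lambert. Maximum of the characteristic polynomial of the Ginibre ensemble. *Comm. Math. Phys.* 378 (2020).

[LLM] B. Landon, P. Lopatto, J. Marcinek. Comparison theorem for some extremal eigenvalue statistics. *Ann. Probab.* 48 (2020).

[LLZ] G. Lambert, T. Leblé, O. Zeitouni. Law of large numbers for the maximum of the two-dimensional Coulomb gas potential. arXiv:2303.09912.

[LS] T. Leblé, S. Serfaty. Fluctuations of two dimensional Coulomb gases. *Geom. Funct. Anal.* 28 (2018).

[Ly] R. Lyons. Determinantal probability: basic properties and conjectures. *Proc. ICM* (2014).

[MRV] T. Madaule, R. Rhodes, V. Vargas. Glassy phase and freezing of log-correlated Gaussian potentials. *Ann. Appl. Probab.* 26 (2016).

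[PDL] A. Poinas, B. Delyon, F. Lavancier. Mixing properties and central limit theorem for associated point processes. *Bernoulli* 25 (2019).

[Pe] L. Peilen. On the maximum of the potential of a general two-dimensional Coulomb gas. arXiv:2403.00670.

[Po] E. Powell. Critical Gaussian multiplicative chaos: a review. *Markov Process. Related Fields* 27 (2021).

[PZ1] E. Paquette, O. Zeitouni. The maximum of the CUE field. *Int. Math. Res. Not.* (2018).

[PZ2] E. Paquette, O. Zeitouni. The extremal landscape for the CβE ensemble. arXiv:2209.06743.

[RV] B. Rider, B. Virág. The noise in the circular law and the Gaussian free field. *Int. Math. Res. Not.* (2007).

[SX] K. Schnelli, Y. Xu. Convergence rate to the Tracy–Widom laws for the largest eigenvalue of Wigner matrices. *Comm. Math. Phys.* 393 (2022).
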